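\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\p}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Os}{{\Omega^s}}
\newcommand{\Of}{{\Omega^f}}
\newcommand{\Ds}{\mathscr{D}_s}
\newcommand{\Df}{\mathscr{D}_f}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\II}{\mathcal{I}}
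\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\slip}{\mathbf{s}}
\newcommand{\hh}{\mathrm{h}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[The Euler equations coupled to an elastic body]
{Well-posedness of the 3-D Euler equations coupled to a nonlinear elastic body and the critical slip speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the motion of a nonlinear elastic body immersed in an inviscid fluid is locally well-posed in Sobolev spaces, with no loss of derivatives. The fluid may be compressible or incompressible and has arbitrary vorticity. Both the normal velocity and the stress are matched on the moving interface, and there is no viscosity, surface tension or bending stiffness. Since the two media slide along each other, a stability condition is needed. For an isotropic body in a hydrostatic state, our condition holds when the slip is below an explicit critical speed, which is larger than the Rayleigh speed; above that speed the linearized problem is ill-posed. The proof adapts the method of Coutand, Hole and Shkoller for liquids with surface tension. It is carried out in coordinates that slide relative to both media, in which the boundary integral that appears to lose a derivative becomes part of a coercive energy.
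\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\subsection{The fluid--solid system in Eulerian variables}

Let $\OO\subset\mathbb R^3$ be a bounded smooth container, and let the smooth open set $\Os\Subset\OO$ be the reference configuration of an elastic body of unit density. Put $\Gamma=\p\Os$ and assume that $\Of=\OO\setminus\overline{\Os}$ is connected. If $\phi(t)$ is the deformation of the body, the fluid fills $\Of(t)=\OO\setminus\phi(t,\overline{\Os})$. The equations of motion are
\begin{subequations}\label{EE}
\begin{alignat}{2}
\phi_{tt}-\Div W_F(D\phi)&=0&\quad&\text{in }\Os,\label{EE.a}\\
u_t+u\cdot Du+D\hh&=0&&\text{in }\Of(t),\\
c^{-2}(\hh_t+u\cdot D\hh)+\Div u&=0&&\text{in }\Of(t),\\
W_F(D\phi)N+(p\circ\phi)\cof(D\phi)N&=0&&\text{on }\Gamma,\label{EE.d}\\
(u\circ\phi-\phi_t)\cdot n&=0&&\text{on }\Gamma,\label{EE.e}\\
u\cdot N&=0&&\text{on }\p\OO,\label{EE.f}\\
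(\phi,\phi_t,u,\hh)|_{t=0}&=(\phi_0,\phi_1,u_0,\hh_0).&&
\end{alignat}
\end{subequations}
Here $N$ is the unit normal to $\p\Of=\Gamma\cup\p\OO$ pointing into $\Of$, and $n$ is the unit normal to the moving interface pointing into the fluid. The stored energy $W$ is a smooth function on $\{\det F>0\}$, and the subscript $F$ denotes differentiation with respect to the matrix $F$. The fluid has velocity $u$ and enthalpy $\hh$. Its pressure, density and sound speed are
\[
p=P(\hh),\qquad \rho=P'(\hh)>0,\qquad c^{-2}=P''(\hh)/P'(\hh),
\]
where $P$ is smooth on an open interval $I$. We treat two cases together:
\[
\iota=1:\ \ P''>0\ \text{ (compressible)},\qquad\quad
\iota=0:\ \ P''\equiv0\ \text{ (incompressible, $c=\infty$)}.
\]
The first includes the laws $p=\alpha\rho^\gamma-\beta$ away from vacuum. Condition \eqref{EE.d} balances the stresses. Condition \eqref{EE.e} leaves the tangential velocity free to jump, so that the interface is a vortex sheet.

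\subsection{Prior results on fluids interacting with solids}

\subsubsection{The viscous setting}
Local well-posedness for an elastic body in a Navier--Stokes fluid was proved by Coutand and Shkoller, for linear elasticity in \cite{CS05} and for quasilinear elasticity in \cite{CS06}. The velocity is then continuous, so one Lagrangian map serves both media, and the viscosity controls its trace.

\subsubsection{The inviscid setting}
For an inviscid fluid, the known results concern boundaries that are stiffer than an elastic body at high frequency. These include a rigid body (see Rousset and Su \cite{RS} for the compressible case), a fourth-order plate (Kukavica and Tuffaha \cite{KT}), and a free surface with surface tension (Coutand, Hole and Shkoller \cite{CHS}). There is also a theory of vortex sheets in neo-Hookean elastic fluids \cite{LWZ,CHWY}. It assumes that all columns of the deformation tensor are tangent to the sheet, which excludes the deformation of a solid body. In the compressible case it loses derivatives, as does the theory of supersonic vortex sheets \cite{CoSe}.

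The incompressible problem with a three-dimensional elastic body was recently taken up by Kukavica, Tuffaha and Xu \cite{KTX}, who call it the \emph{Euler immersion problem} and model the body by a scalar linear wave equation. They show that the direct Sobolev energy method loses one derivative when both velocity and stress are matched. They then prove well-posedness in analytic spaces with the stress condition omitted, and give an example in which no analytic solution satisfies both conditions. We know of no earlier existence theorem for the fully coupled problem, compressible or incompressible. We prove one for the physical system \eqref{EE}, in Sobolev spaces and for large data.

\subsection{Fixing the domain and sliding Lagrangian variables}

A \emph{frame} is a pair $(Y,\eta_*)$. Here $Y\in C_c^\infty(\OO)$ is a divergence-free vector field tangent to $\Gamma$, with flow $\Theta_t$, and $\eta_*(t)$ is a smooth family of orientation-preserving diffeomorphisms of $\overline\OO$. Let $\mathcal E$ be the extension operator from $\Os$ to $\OO$ of Section~\ref{sec:notation}, and set
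\[
\eta(t)=\phi(t)\circ\Theta_t\ \text{ in }\Os,\qquad
\eta=\eta_*+\mathcal E(\eta-\eta_*)\ \text{ in }\OO .
\]
As long as $\eta(t)$ is a diffeomorphism of $\overline\OO$, define
\begin{gather*}
A=[D\eta]^{-1},\qquad J=\det D\eta,\qquad a=JA,\qquad v=u\circ\eta,\qquad h=\hh\circ\eta,\\
z=A(v-\eta_t),\qquad \Ds=\p_t-Y\cdot D,\qquad \Df=\p_t+z\cdot D .
\end{gather*}
Thus $\Ds$ and $\Df$ are the material derivatives of the solid and of the fluid, and $v=\Df\eta$. With $\WW(t,x,F)=W(F\,[D\Theta_t(x)]^{-1})$, the chain rule and the Piola identity turn \eqref{EE} into
\begin{subequations}\label{NL}
\begin{alignat}{2}
\NN_1&:=\Ds^2\eta-\Div\WW_F(t,x,D\eta)=0&\quad&\text{in }\Os,\\
\NN_2&:=\Df v+A^TDh=0&&\text{in }\Of,\\
\NN_3&:=Jc^{-2}\Df h+\Div(av)=0&&\text{in }\Of,\\
\NN_4&:=\WW_F(t,x,D\eta)N+P(h)a^TN=0&&\text{on }\Gamma,\\
&\qquad z\cdot N=0&&\text{on }\p\Of.\label{NL.e}
\end{alignat}
\end{subequations}
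A \emph{state} is a triple $U=(\eta,z,h)$ such that $\eta$ is extended from $\Os$ as above, each $\eta(t)$ is a diffeomorphism, $h$ takes values in $I$, and \eqref{NL.e} holds. We then put $v=\Df\eta$ and write the remaining equations as $\NN(U)=0$. On $\p\OO$, condition \eqref{NL.e} is equivalent to $av\cdot N=0$.

\subsection{The higher-order energy functions}

Let $\tn{f}_k=\sum_{j=0}^k\norm{\p_t^jf(t)}_{k-j}$, where $\norm\cdot_s$ is the $H^s$-norm, and let $\tn f_{-1}=0$. For $\xi$ on $\Os$ and $w,q$ on $\Of$ we define
\begin{equation}\label{energy}
E_k(\xi,w,q)=\tn{\xi}_{k+1}+\tn{w}_k+\tn{Dq}_{k-1}+\tn{q}_{k-1+\iota}.
\end{equation}
The energy of a state is $E_k(t)=E_k(\eta-\eta_*,v,h)$. When $\iota=0$ it does not contain $\p_t^kh$.

\subsection{The initial data}\label{sec:data}

\subsubsection{Regularity and compatibility}
Let $m\ge4$ be an integer. We assume that $\phi_0$ is the restriction of an $H^{m+1}$-diffeomorphism $\Phi_0$ of $\overline\OO$ which is the identity near $\p\OO$, and that
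\begin{equation}\label{reg}
\phi_1\in H^m(\Os),\qquad u_0,\hh_0\in H^m(\Of(0)),\qquad \hh_0\big(\overline{\Of(0)}\big)\subset I .
\end{equation}
The data are \emph{compatible to order $m$} if they can be completed by functions
\begin{equation}\label{jets}
\phi_j\in H^{m+1-j}(\Os)\ \ (j\le m+1),\qquad u_j,\hh_j\in H^{m-j}(\Of(0))\ \ (j\le m)
\end{equation}
with the following property. If these functions are substituted for the time-derivatives of $\phi,u,\hh$ at $t=0$, then \eqref{EE.a}--\eqref{EE.f} and their first $m-1$ time-derivatives hold at $t=0$.

\subsubsection{The stability condition}
Fix $x\in\Gamma$. Let $F=D\phi_0(x)$, let $\rho_s=1/\det F$, and evaluate $n,p,\rho,c$ at $\phi_0(x)$ at time zero. The \emph{slip} and the \emph{elastic form} at $x$ are
\[
\slip=u_0(\phi_0(x))-\phi_1(x),\qquad \mathsf C(M)=\rho_s\,(W+p\det)_{FF}(F)[MF,MF].
\]
For a vector $V\perp n$, and for a vector field $\xi$ and a function $\varphi$ in $C_c^\infty(\mathbb R^3)$, set $\mathbb H^\pm=\{\pm y\cdot n>0\}$ and
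\begin{align*}
\mathcal Q_{x,V}(\xi,\varphi)={}&\int_{\mathbb H^-}\big(\mathsf C(D\xi)-\rho_s|V\cdot D\xi|^2\big)
+\rho\int_{\mathbb H^+}\big(|D\varphi|^2-c^{-2}|(\slip-V)\cdot D\varphi|^2\big)\\
&-2\rho\int_{\p\mathbb H^+}(\xi\cdot n)\,(\slip-V)\cdot D\varphi .
\end{align*}

\begin{defn}[Stability]\label{def:stable}
The data are stable if the following hold.
\begin{itemize}
\item[(S1)] $W_{FF}(D\phi_0)[b\otimes k,b\otimes k]>0$ in $\overline\Os$ for all nonzero $b,k\in\mathbb R^3$.
\item[(S2)] For each $x\in\Gamma$ there are $V\perp n$ and $\delta>0$ such that, for all $\xi$ and $\varphi$,
\[
\mathcal Q_{x,V}(\xi,\varphi)\ge\delta\big(\norm{D\xi}^2_{L^2(\mathbb H^-)}+\norm{D\varphi}^2_{L^2(\mathbb H^+)}\big).
\]
\end{itemize}
\end{defn}

Both conditions are open. For $\slip=V=0$ they are the usual coercivity conditions for an elastic body under a pressure load. They place no restriction on the fluid velocity away from the interface.

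\subsection{Main results}

\begin{thm}[Existence and uniqueness]\label{thm:main}
Let $\iota\in\{0,1\}$ and $m\ge4$. Suppose that the data
\begin{enumerate}
\item have the regularity stated in Section~\ref{sec:data},
\item are compatible to order $m$, and
\item are stable.
\end{enumerate}
Then there are a frame, a time $T>0$, a constant $M_0$, and a solution of \eqref{NL}, hence of \eqref{EE}, on $[0,T]$ such that
\[
\operatorname*{ess\,sup}_{t\in[0,T]}E_m(t)\le2M_0 .
\]
It is the only solution with $E_4\in L^\infty(0,T)$.

The same frame, $T$ and $M_0$ serve for any family of compatible data for which the norms in \eqref{jets} are bounded and $(\eta,\eta_t,v,h)|_{t=0}$ is close enough to its given value in $C^2\times C^1\times C^1\times C^1$. Two such solutions satisfy
\begin{equation}\label{lip}
\sup_{[0,T]}E_0(\eta^1-\eta^2,v^1-v^2,h^1-h^2)\le C\,E_0(\eta^1-\eta^2,v^1-v^2,h^1-h^2)\big|_{t=0}.
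\end{equation}
\end{thm}

Our second theorem evaluates (S2) when
\begin{equation}\label{lame}
\mathsf C(M)=\lambda_s(\tr M)^2+2\mu_s|\operatorname{sym}M|^2,\qquad \mu_s>0,\quad\lambda_s+\mu_s>0 .
\end{equation}
The elastic form has this shape when $W$ is isotropic and frame-indifferent and $F$ is a multiple of a rotation, because \eqref{EE.d} then makes $F$ a critical point of $W+p\det$. Put
\begin{gather*}
\alpha=\Big(1-\frac{\rho_s\tau^2}{\lambda_s+2\mu_s}\Big)^{1/2},\qquad
\beta=\Big(1-\frac{\rho_s\tau^2}{\mu_s}\Big)^{1/2},\qquad
\gamma=\Big(1-\frac{\sigma^2}{c^2}\Big)^{1/2},\\
\II_s(\tau)=\mu_s\frac{4\alpha\beta-(1+\beta^2)^2}{\alpha(1-\beta^2)},\qquad
\II_f(\sigma)=\frac{\rho\sigma^2}{\gamma}.
\end{gather*}
The singularity of $\II_s$ at $\tau=0$ is removable. Its only zero in $(0,\sqrt{\mu_s/\rho_s})$ is the Rayleigh speed $c_R$; see \cite{Ach}. We define the \emph{critical slip speed}
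\begin{equation}\label{sstar}
s_*=\sup\{\tau+\sigma:\ 0\le\tau<c_R,\ \ 0\le\sigma<c,\ \ \II_f(\sigma)<\II_s(\tau)\}.
\end{equation}

\begin{thm}[The critical slip speed]\label{thm:crit}
Assume \eqref{lame} at $x\in\Gamma$. Then $c_R<s_*<\infty$, and the following hold.
\begin{enumerate}
\item If $|\slip|<s_*$, then {\rm(S2)} holds at $x$.
\item If $|\slip|>s_*$, then the linearization of \eqref{EE} about the planar flow with these constant coefficients is ill-posed in the sense of Hadamard. It has surface modes of every wave number $j>0$ that grow like $e^{\delta jt}$, with $\delta>0$ independent of $j$.
\end{enumerate}
\end{thm}

\begin{rem}
By interpolation, \eqref{lip} gives H\"older dependence on the data in every norm weaker than that of $E_m$. We do not prove continuity in the top norm. The sharpness in Theorem~\ref{thm:crit} concerns the linearized problem under \eqref{lame}; we do not claim that (S2) is necessary for anisotropic bodies.
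\end{rem}

\begin{rem}
There are many compatible data with nonzero slip. Let $W_F(\mathrm{Id})=0$, with \eqref{lame} at $F=\mathrm{Id}$, $p=0$. Take any smooth Euler flow in the fixed domain $\Of$ whose pressure is small on $\Gamma$; this can be arranged by multiplying $P$ by a small constant. Prescribe $\phi(t,x)=x$ on $\Gamma$. Then \eqref{EE.d} determines the normal derivative of $\phi$, and \eqref{EE.a} determines all higher normal derivatives. Borel's lemma gives a map $\phi$, with $\phi(0)$ $C^1$-close to the identity, whose Cauchy data are compatible to every order. The slip is $u_0|_\Gamma$.
\end{rem}

\subsection{Structure of the proofs}

\subsubsection{The method of \cite{CHS}}
Our starting point is the key idea of \cite{CHS}. The fluid acceleration is a gradient, so the vorticity is transported and can be estimated separately. What remains is controlled by an energy estimate for the time-differentiated problem, in which the stress condition converts the pressure integral on $\Gamma$ into potential energy. Approximations must respect this structure. Accordingly, artificial viscosity is applied only to the gradient part of the motion, in the form $f+\kappa f_t$, and the compatibility of smoothed data is restored by adding Taylor polynomials in time to the equations. We use each of these devices, with the elastic energy in place of the surface area.

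\subsubsection{The effect of slip}
Let $(\xi,w,q)$ be a highest-order derivative of $(\eta,v,h)$. In the Lagrangian variables of the solid, the standard energy estimate leaves an integral of the form
\[
\int_\Gamma q\;n\cdot(\slip\cdot D\xi),
\]
while it controls at best $q\in L^2$ and $\xi\in H^1$. One derivative is missing, as in \cite[Section~2]{KTX}. By Theorem~\ref{thm:crit}, this integral cannot be an error term.

We differentiate instead along a frame that slides with velocity $V$ relative to the solid, and we split $w$ into a gradient $D\varphi$ and a transported part. The integral above then becomes an exact time-derivative, and the resulting potential energy is $\mathcal Q_{x,V}$ to leading order. This is done in Sections~\ref{sec:frame} and~\ref{sec:basic}. The remaining boundary commutators are absorbed in the test function for the solid, so no trace of the top-order pressure is ever estimated. Section~\ref{sec:higher} contains the higher-order estimates.

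It is classical that waves on a compliant wall can have negative energy, and that Kelvin--Helmholtz instability sets in when waves of opposite energy coalesce \cite{Lan,Ben}. The dispersion relation in Section~\ref{sec:crit} is of this classical type. A related use of a second conservation law to produce a coercive energy is Trakhinin's secondary symmetrization for current-vortex sheets \cite{Tra}.

\subsubsection{Construction of solutions}
In Section~\ref{sec:smooth} we solve the linear problem by vanishing viscosity, and obtain smooth solutions of the nonlinear problem from the Nash--Moser theorem. That theorem is applied only to $C^\infty$ data. The time of existence and the regularity come from the a priori estimates, so no derivatives are lost (Section~\ref{sec:wp} and Appendix~\ref{app}).

\section{Preliminaries}

\subsection{Notation}\label{sec:notation}

We write $D$ for the spatial gradient and $\p=(\p_t,D)$. Norms are taken over $\Os$ or $\Of$, according to where the function is defined. The $C^k$-norms of time-dependent functions include time-derivatives. All time intervals have length at most $1$. A smooth function is \emph{flat} at $t_0$ if all its derivatives vanish there; by default $t_0=0$. We fix $\vartheta\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and $\Pi$ denotes a generic polynomial with nonnegative coefficients.

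The operator $\mathcal E$ is Seeley's extension \cite{See} followed by a cutoff, so that $\mathcal Ef=0$ near $\p\OO$. It is bounded on $H^k$ and $C^k$ for all $k\ge0$. A function given on one side of $\Gamma$ is extended to the other side in this way when needed, without change of notation.

Let $d\in C^\infty(\overline\OO)$ vanish only on $\p\Of$ and agree near $\p\Of$ with the signed distance, positive in $\Of$. We extend $N$ as $Dd$. A vector field is \emph{tangent} if its normal component vanishes on $\p\Of$. Let $Z_0=\p_t$, and let $Z_1,\dots,Z_6$ be the components of $d\,D$ and $N\times D$. We write $Z^\alpha$ for a product of $|\alpha|$ of these fields. If $X$ is tangent, then $|X\cdot Df|\le C\norm X_{C^1}\sum_i|Z_if|$.

\subsection{Differentiation identities}

The Piola identity gives $\Div(aw)=\tr(aDw)$. Let $a'[M]$ be the derivative of $a$ with respect to $D\eta$ in the direction $M$. Differentiating the Piola identity, and using the symmetry of second derivatives, we obtain
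\begin{equation}\label{swap}
\Div\big(a'[D\xi]\,v\big)={\det}_{FF}(D\eta)[D\xi,Dv]=\Div\big(a'[Dv]\,\xi\big).
\end{equation}
The operator $\curl_\eta w=(A^TD)\times w$ satisfies $\curl_\eta(A^TDq)=0$. For a vector field $X$, put
\[
\hat Z_0X=X_t,\qquad \hat Z_iX=[Z_i,X]+(\Div Z_i)X\quad(i\ge1).
\]
With the convention $\Div Z_0=0$, we have
\begin{equation}\label{lie}
\Div\hat Z_iX=(Z_i+\Div Z_i)\Div X .
\end{equation}
If $X\cdot N=0$ on $\p\OO$, then $\hat Z_iX\cdot N=0$ on $\p\OO$.

\subsection{General inequalities}

For integers $s\ge2$ and $n_i\ge0$ with $n=\sum n_i\le s$, Sobolev multiplication gives
\begin{equation}\label{prod}
\norm{f_1\cdots f_r}_{s-n}\le C\prod_i\norm{f_i}_{s-n_i}.
\end{equation}
Let $\BB f=D\theta$, where $\Delta\theta=f$ in $\Of$, $\theta=0$ on $\Gamma$, and $N\cdot D\theta=0$ on $\p\OO$. Then $\Div\BB f=f$ and
\begin{equation}\label{B}
\norm{\BB f}_{s+1}\le C\norm f_s\ \ (s\ge0),\qquad
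\norm{\BB\Div X}_0\le\norm X_0\ \text{ if }X\cdot N=0\text{ on }\p\OO .
\end{equation}

\begin{lem}\label{lem:pair}
If $X\in C^1(\overline\Of)$ is tangent, then
\[
\Big|\int_\Gamma\psi\,X\cdot D\theta\Big|\le C\big(\norm X_{C^0}\norm\psi_1+\norm X_{C^1}\norm\psi_0\big)\norm{D\theta}_{L^2(\Of)}.
\]
In particular the integral extends by continuity to $\psi,\theta\in H^1$.
\end{lem}

\begin{proof}
After a cutoff, $\psi=0$ near $\p\OO$. By the divergence theorem, the integral equals $\int_\Of\curl(\psi\,N\times X)\cdot D\theta$.
\end{proof}

\subsection{The Nash--Moser theorem}

We use the following statement, in the terminology of Hamilton \cite[Theorems II.3.1.1 and III.1.1.1]{Ham}.

\begin{thm}\label{thm:NM}
Let $\mathbf X$ and $\mathbf Y$ be tame Fr\'echet spaces, and let $\Phi$ be a smooth tame map from a neighborhood $\mathbf U$ of $0\in\mathbf X$ to $\mathbf Y$, with $\Phi(0)=0$. Suppose that $\Phi'(V)$ is bijective for all $V\in\mathbf U$, and that $(V,f)\mapsto\Phi'(V)^{-1}f$ is continuous and tame. Then $\Phi$ maps every neighborhood of $0$ onto a neighborhood of $0$.
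\end{thm}

\section{The choice of the frame}\label{sec:frame}

For a state $U$, define
\[
G=\rho\,aA^T,\qquad e=\rho Jc^{-2},\qquad \nu=\rho\,a^TN,\qquad \AAA=\WW_{FF}(t,x,D\eta)+\hat p\,{\det}_{FF}(D\eta),
\]
where $\hat p$ is the extension of $P(h)$ to $\Os$. For $\xi\in H^1(\Os)$ and $\varphi\in H^1(\Of)$, let
\begin{equation}\label{Q}
\begin{aligned}
Q(\xi,\varphi)={}&\int_\Os\big(\AAA D\xi:D\xi-|Y\cdot D\xi|^2\big)+\int_\Of\big(GD\varphi\cdot D\varphi-e|z\cdot D\varphi|^2\big)\\
&-2\int_\Gamma(\nu\cdot\xi)\,z\cdot D\varphi .
\end{aligned}
\end{equation}

\begin{defn}[Admissible states]
A state is $K$-admissible on a time interval if $\norm{(\p\eta,v,h)}_{C^2}\le K$, $J\ge K^{-1}$, $\operatorname{dist}(h,\mathbb R\setminus I)\ge K^{-1}$, and at each time
\begin{equation}\label{garding}
Q(\xi,\varphi)\ge K^{-1}\big(\norm\xi_1^2+\norm{D\varphi}_0^2\big)-K\norm\xi_0^2\qquad\text{for all }\xi,\varphi .
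\end{equation}
\end{defn}

By Lemma~\ref{lem:pair}, inequality \eqref{garding} survives, with a slightly larger $K$, under small changes of $t$ and small $C^1$ changes of $(\p\eta,v,h)(t)$. So does the property that $\eta(t)$ is a diffeomorphism. Testing \eqref{garding} with rapidly oscillating $\xi$, and recalling that $\det_{FF}$ vanishes on rank-one matrices, we find
\begin{equation}\label{LH}
\WW_{FF}[b\otimes k,b\otimes k]\ge K^{-1}|b|^2|k|^2\quad\text{in }\overline\Os .
\end{equation}

\begin{lem}\label{lem:frame}
If the data are stable, there is a frame for which $\eta(0)$ is a diffeomorphism and \eqref{garding} holds at $t=0$ for some $K$.
\end{lem}

\begin{proof}
\emph{Step 1: The field $Y$.} After a rotation taking $n$ to a fixed vector, $\mathcal Q_{x,V}$ depends continuously on $(x,V)$ as a form bounded by $\norm{D\xi}_0^2+\norm{D\varphi}_0^2$. For the boundary term this follows from the identity in the proof of Lemma~\ref{lem:pair}. The form is also concave in $V$. A partition of unity and a mollification therefore give a smooth tangent field $Y_0$ on $\Gamma$ such that (S2) holds with $V=D\phi_0Y_0$ and a uniform $\delta$. Oscillating test functions show that
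\begin{equation}\label{sub}
W_{FF}(D\phi_0)[b\otimes k,b\otimes k]>(Y_0\cdot k)^2|b|^2\ \ (b,k\ne0),\qquad|\slip-V|<c\qquad\text{on }\Gamma .
\end{equation}
Extend $Y_0$ constantly along the normals. Choose $\omega\in C_c^\infty(-1,1)$ with $\omega(0)=0$, $\omega'(0)=1$ and $|\omega'|\le1$. Near $\Gamma$ set
\[
Y=\curl\big(\varepsilon\,\omega(d/\varepsilon)\,Y_0\times N\big)=\omega'(d/\varepsilon)Y_0+O(\varepsilon),
\]
and set $Y=0$ elsewhere. Then $\Div Y=0$ and $Y=Y_0$ on $\Gamma$. By (S1), for small $\varepsilon$ the first inequality in \eqref{sub} holds throughout $\overline\Os$ with $Y$ in place of $Y_0$.

\emph{Step 2: The initial velocity of the frame.} Let $\eta_1=\phi_1+D\phi_0Y$ in $\Os$. In $\Of$ let $\eta_1=\chi\,\mathcal E\eta_1+(1-\chi)\,u_0\circ\Phi_0$, where $0\le\chi\le1$ equals $1$ near $\Gamma$ and is supported in a thin collar. By \eqref{sub}, $|u_0\circ\Phi_0-\eta_1|<c$ in $\overline\Of$. Form $Q$ with $(\eta,\eta_t)=(\Phi_0,\eta_1)$. Then $G-e\,z\otimes z$ is positive definite, so $Q(0,\varphi)\ge\delta\norm{D\varphi}_0^2$, after decreasing $\delta$.

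\emph{Step 3: G\aa rding's inequality.} If the coefficients of $Q$ are frozen at $x\in\Gamma$, the linear change of variables $D\phi_0(x)$ turns $Q$ into $\mathcal Q_{x,V}$. At all other points the frozen form is coercive by Steps 1 and 2. Use a fine partition of unity $\sum\chi_j^2=1$ and flatten $\Gamma$ in each boundary patch. Localization costs $C\norm{(\xi,\varphi)}_1\norm{(\xi,\varphi)}_0$. Freezing costs a term of the same kind and a small multiple of $\norm{(\xi,\varphi)}_1^2$; for the boundary integral we use Lemma~\ref{lem:pair}. Hence, with a smaller $\delta$,
\[
Q(\xi,\varphi)\ge\delta\big(\norm\xi_1^2+\norm{D\varphi}_0^2\big)-C\big(\norm\xi_0^2+\norm\varphi_0^2\big).
\]
Suppose that \eqref{garding} fails for every $K$. Then there are $(\xi_j,\varphi_j)$ with $\norm{\xi_j}_1^2+\norm{D\varphi_j}_0^2=1$, $\int\varphi_j=0$ and $Q(\xi_j,\varphi_j)+j\norm{\xi_j}_0^2\le1/j$. A subsequence converges to some $(0,\varphi)$, weakly in $H^1$ and strongly in $L^2$. Therefore
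\[
Q(\xi_j,\varphi_j)=Q(0,\varphi)+Q(\xi_j,\varphi_j-\varphi)+o(1)\ge\delta+o(1),
\]
which is a contradiction.

\emph{Step 4: The map $\eta_*$.} Choose a smooth diffeomorphism $\Phi_*$, equal to the identity near $\p\OO$ and $C^2$-close to $\Phi_0$. Choose a smooth field $V_*$, tangent to $\p\OO$, with $V_*\circ\Phi_*$ $C^1$-close to $\eta_1$. Let $\eta_*(t)=\exp(tV_*)\circ\Phi_*$. In this frame $(\eta,\eta_t)|_{t=0}$ is as close as we wish to $(\Phi_0,\eta_1)$ in $C^2\times C^1$, and \eqref{garding} persists.
\end{proof}

This frame is fixed from now on, and all constants may depend on it.

\section{The linear problem and its basic energy estimate}\label{sec:basic}

Given a state $U$, consider the following system for $(\xi,w,q)$:
\begin{subequations}\label{L}
\begin{alignat}{2}
\Ds^2\xi-\Div(\WW_{FF}D\xi)&=f_1&\quad&\text{in }\Os,\label{L.a}\\
\Df w+A^TDq&=f_2&&\text{in }\Of,\label{L.b}\\
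Jc^{-2}\Df q+\Div(aw)&=\iota f_3+\Div g_1&&\text{in }\Of,\label{L.c}\\
(\AAA D\xi)N+q\nu&=g_2&&\text{on }\Gamma,\label{L.d}\\
a(w-\Df\xi)\cdot N&=g_3&&\text{on }\Gamma,\label{L.e}\\
(aw-g_1)\cdot N&=0&&\text{on }\p\OO.\label{L.f}
\end{alignat}
\end{subequations}
The functions $g_i$ are defined on all of $\Of$. We measure the forcing by
\[
\FF_k(t)=\sum_{i=1}^3\big(\tn{f_i}_k+\tn{g_i}_{k+1}\big),\qquad k\ge-1 .
\]

\begin{prop}[The basic energy estimate]\label{prop:basic}
Let $U$ be $K$-admissible on $[0,T]$. Let $\xi\in C^2$ and $w,q,g_i\in C^1$ satisfy \eqref{L}. Then $E_0=E_0(\xi,w,q)$ obeys
\[
E_0(t)\le C(K)\Big(E_0(0)+\FF_{-1}(0)+\int_0^t\FF_0\Big).
\]
\end{prop}

\begin{proof}
We write $\simeq$ for equality up to terms bounded by $C(E_0+\FF_{-1})(E_0+\FF_0)$.

\subsection*{Step 1: Rewriting the system}
Set $\bar w=w-a^{-1}g_1$, $\mu=D\eta^T\bar w$ and $\psi=\nu\cdot\xi$, so that $G\mu=\rho a\bar w$. Then
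\begin{subequations}\label{M}
\begin{alignat}{2}
\Ds^2\xi-\Div(\AAA D\xi)&=\tilde f_1&\quad&\text{in }\Os,\label{M.a}\\
\Df\mu+Dz^T\mu+Dq&=\tilde f_2&&\text{in }\Of,\label{M.b}\\
(eq)_t+\Div(eqz+G\mu)&=\iota\tilde f_3&&\text{in }\Of,\label{M.c}\\
(\AAA D\xi)N+q\nu&=g_2&&\text{on }\Gamma,\label{M.d}\\
G\mu\cdot N-\psi_t-\Div_\Gamma(\psi z)&=\tilde g_3&&\text{on }\Gamma,\label{M.e}\\
G\mu\cdot N&=0&&\text{on }\p\OO,\label{M.f}
\end{alignat}
\end{subequations}
where $\Div_\Gamma$ is the surface divergence and
\begin{equation}\label{tildes}
\begin{aligned}
\tilde f_1&=f_1-({\det}_{FF}D\xi)D\hat p,\\
\tilde f_2&=D\eta^T\big(f_2-\Df(a^{-1}g_1)\big)+Dv^T\bar w,\\
\tilde f_3&=\rho f_3+\big(e_t+\Div(ez)\big)q+D\rho\cdot a\bar w,\\
\tilde g_3&=\rho(g_3-g_1\cdot N)-(\Df\nu+\nu\Div_\Gamma z)\cdot\xi .
\end{aligned}
\end{equation}
Recall that $e=0$ and $D\rho=0$ when $\iota=0$. We have
\[
\sum_i\norm{\tilde f_i}_0+\tn{\tilde g_3}_1\le C(E_0+\FF_0),\qquad\norm{\tilde g_3}_0\le C(\norm\xi_0+\FF_{-1}).
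\]

\subsection*{Step 2: The transported part of the velocity}
Decompose $\mu=D\varphi+b$, where $\int_\Of\varphi=0$ and
\begin{equation}\label{orth}
\int_\Of Gb\cdot D\theta=0\qquad\text{for all }\theta\in H^1(\Of).
\end{equation}
This is a Neumann problem, and $\varphi\in C^0_tH^2\cap C^1_tH^1$. Since $\Df D\varphi+Dz^TD\varphi=D\Df\varphi$, equation \eqref{M.b} becomes
\begin{equation}\label{b}
\Df b+Dz^Tb+D\pi=\tilde f_2,\qquad\pi:=q+\Df\varphi .
\end{equation}
Test this with $Gb$. The gradient drops out by \eqref{orth}, and $z$ is tangent, so
\begin{equation}\label{Eb}
\frac d{dt}\int_\Of Gb\cdot b\simeq0 .
\end{equation}
Next let $B=Gb$. For smooth $\theta$, \eqref{orth} gives $\int B_t\cdot D\theta=0$ and $\int B\cdot D(z\cdot D\theta)=0$. Integrating by parts along $z$, we obtain
\[
\int_\Of\Df B\cdot D\theta=\int_\Of(B\cdot Dz-B\Div z)\cdot D\theta .
\]
By density this holds for $\theta=\pi$. Testing \eqref{b} with $GD\pi$ therefore yields
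\begin{equation}\label{pi}
\norm{D\pi}_0\le C(\norm b_0+\norm{\tilde f_2}_0)\le C(E_0+\FF_0).
\end{equation}

\subsection*{Step 3: The energy identity for the fluid}
The outer normal of $\Of$ is $-N$. By \eqref{M.c}, \eqref{M.e}, \eqref{M.f} and \eqref{orth}, every $\theta\in H^1(\Of)$ satisfies
\[
\int_\Of(eq)_t\theta-\int_\Of(eqz+GD\varphi)\cdot D\theta-\int_\Gamma(\psi_t+\tilde g_3)\theta+\int_\Gamma\psi\,z\cdot D\theta=\iota\int_\Of\tilde f_3\theta .
\]
We choose
\[
\theta=q+z\cdot D\varphi=\pi-\varphi_t .
\]
We use the first expression where $\theta$ is undifferentiated and the second where it is differentiated. The terms containing $D\pi$, and the term $\int_\Gamma\tilde g_3\,z\cdot D\varphi$, are $\simeq0$ by \eqref{pi} and Lemma~\ref{lem:pair}. The right-hand side is $\simeq0$ as well. What remains is
\begin{multline*}
\int_\Of\big((eq)_tq+(eq)_t\,z\cdot D\varphi+eq\,z\cdot D\varphi_t+GD\varphi\cdot D\varphi_t\big)\\
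-\int_\Gamma\big(\psi_t\,z\cdot D\varphi+\psi\,z\cdot D\varphi_t\big)\simeq\int_\Gamma q(\psi_t+\tilde g_3).
\end{multline*}
Since $z_t$ is tangent, Lemma~\ref{lem:pair} gives $\int_\Gamma\psi\,z_t\cdot D\varphi\simeq0$. Thus
\begin{multline}\label{Ef}
\frac12\frac d{dt}\Big[\int_\Of\big(e|q+z\cdot D\varphi|^2+GD\varphi\cdot D\varphi-e|z\cdot D\varphi|^2\big)-2\int_\Gamma\psi\,z\cdot D\varphi\Big]\\
\simeq\int_\Gamma q(\psi_t+\tilde g_3).
\end{multline}

\subsection*{Step 4: The energy identity for the solid}
Let $\chi$ be the field $(\tilde g_3+\nu_t\cdot\xi)\,\nu/|\nu|^2$, cut off near $\Gamma$ and extended to $\Os$. Then
\begin{gather*}
\nu\cdot(\xi_t+\chi)=\psi_t+\tilde g_3\ \text{ on }\Gamma,\\
\tn\chi_1\le C(E_0+\FF_0),\qquad\norm\chi_0\le C(\norm\xi_0+\FF_{-1}).
\end{gather*}
Testing \eqref{M.a} with $\xi_t+\chi$ and using \eqref{M.d}, we find
\[
\int_\Os\Ds^2\xi\cdot(\xi_t+\chi)+\int_\Os\AAA D\xi:D\xi_t+\int_\Gamma q(\psi_t+\tilde g_3)\simeq\int_\Gamma g_2\cdot(\xi_t+\chi).
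\]
Because $Y$ is tangent, divergence-free and independent of $t$,
\begin{gather*}
\int_\Os\Ds^2\xi\cdot\xi_t=\frac12\frac d{dt}\int_\Os\big(|\xi_t|^2-|Y\cdot D\xi|^2\big),\qquad
\int_\Os\Ds^2\xi\cdot\chi\simeq\frac d{dt}\int_\Os\Ds\xi\cdot\chi .
\end{gather*}
The formula $\int_\Gamma f=\int_\Os\Div(fN)$ gives
\[
\int_\Gamma g_2\cdot\chi\simeq0,\qquad\int_\Gamma g_2\cdot\xi_t\simeq\frac d{dt}\int_\Os g_2\cdot(N\cdot D\xi).
\]
As $\AAA$ is symmetric, we conclude that
\begin{multline}\label{Es}
\frac12\frac d{dt}\int_\Os\big(|\xi_t|^2+\AAA D\xi:D\xi-|Y\cdot D\xi|^2+2\Ds\xi\cdot\chi-2g_2\cdot(N\cdot D\xi)\big)\\
\simeq-\int_\Gamma q(\psi_t+\tilde g_3).
\end{multline}

\subsection*{Step 5: Concluding the proof}
The pressure integrals in \eqref{Ef} and \eqref{Es} cancel. Define
\begin{align*}
\mathcal H={}&\norm{\xi_t}_0^2+Q(\xi,\varphi)+\int_\Of\big(e|q+z\cdot D\varphi|^2+Gb\cdot b\big)\\
&+2\int_\Os\big(\Ds\xi\cdot\chi-g_2\cdot(N\cdot D\xi)\big)+\Lambda\Big(\norm\xi_0^2+\sum_i\norm{g_i}_0^2\Big).
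\end{align*}
If $\Lambda=\Lambda(K)$ is large, \eqref{garding} shows that $\mathcal H$ is comparable to $(E_0+\FF_{-1})^2$. By \eqref{Eb}, \eqref{Ef} and \eqref{Es}, we have $\mathcal H'\le C\mathcal H^{1/2}(\mathcal H^{1/2}+\FF_0)$. Gronwall's inequality completes the proof.
\end{proof}

\section{Higher-order a priori estimates}\label{sec:higher}

Let $U$ be smooth and $K$-admissible on $[0,T]$. We estimate the linear and the nonlinear problem together.

\smallskip
\emph{Case L.} The triple $(\xi,w,q)$ is a smooth solution of \eqref{L} with smooth forcing, and $k\ge1$. We put $\cc=(\p\eta,v,h)$. A \emph{factor of order $j$} is a component of a $j$th derivative of $(\xi,\p\xi,w,\iota q,g_2)$, or of a $(j-1)$th derivative of $Dq$. A \emph{$k$-monomial} is the product of one factor of order at most $k$ with derivatives of $\cc$, the total order being at most $k+1$.

\smallskip
\emph{Case N.} The state satisfies $\NN(U)=\ff=(\ff_1,\dots,\ff_4)$, where $\ff$ is smooth and $\ff_4$ is defined on all of $\Of$, and $k\ge4$. We put $(\xi,w,q)=(\eta-\eta_*,v,h)$, and we define $\FF_k$ using
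\begin{equation}\label{forcingN}
(f_1,f_2,f_3)=(\ff_1,\ff_2,\iota\ff_3),\qquad(g_1,g_2,g_3)=\big((1-\iota)\BB\ff_3,\ \ff_4,\ 0\big).
\end{equation}
Let $\cc=(\p\eta,v,\iota h,\ff_4)$. A \emph{factor of order $j\ge1$} is a component of a $j$th derivative of $\cc$, or of a $(j-1)$th derivative of $Dh$. A \emph{$k$-monomial} is a product, possibly empty, of factors of order at most $k$, the total order being at most $k+1$.

\smallskip
In both cases derivatives are taken in $(t,x)$. We let $R_k(t)$ be the sum of the $L^2$-norms of all $k$-monomials. The symbol $\RR_k$ denotes any linear combination of $k$-monomials whose coefficients are smooth functions of $(t,x,\cc)$. Thus $\p\RR_{k-1}=\RR_k$ and $\norm{\RR_k}_0\le CR_k$.

\begin{prop}\label{prop:high}
In both cases $E_k=E_k(\xi,w,q)$ satisfies $E_k(t)\le C\,\mathcal M(t)$, where
\[
\mathcal M(t)=(E_k+R_{k-1}+\FF_{k-1})(0)+\int_0^t(E_k+R_k+\FF_k).
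\]
The constant depends only on $k$, $K$ and, in Case N, on $\sup|\ff_4|$.
\end{prop}

\begin{proof}
By the fundamental theorem of calculus,
\begin{equation}\label{ftc}
(E_{k-1}+R_{k-1}+\FF_{k-1})(t)\le C\mathcal M(t).
\end{equation}

\subsection*{Step 1: The differentiated problem}
We claim that for $|\alpha|=k$ the triple $Z^\alpha(\xi,w,q)$ solves \eqref{L}, with forcing of the following form. Each $f_i$ is replaced by a differential operator of order $k$, with fixed smooth coefficients, applied to $f_i$, plus $\RR_k$. Each $g_i$ is replaced by such an operator applied to $g_i$, plus $\RR_{k-1}$.

For the two momentum equations this is Leibniz's rule. The terms with $k+1$ derivatives on $(\p\xi,w,q)$ make up the left-hand sides of \eqref{L.a} and \eqref{L.b}, and all others are $\RR_k$. In these other terms $q$ occurs only through $Dq$.

The fields $Z_i$ are tangent, so we may apply $Z^\alpha$ to the conditions on $\Gamma$. The terms with $k$ derivatives on $(\p\xi,w,q)$ make up the left-hand sides of \eqref{L.d} and \eqref{L.e}. In Case N we use here that the linearization of $z=A(v-\eta_t)$ is $A(w-\Df\xi)$. The remaining terms are $\RR_{k-1}$, except that for $\iota=0$ they contain $Z^\beta q$ with $|\beta|\le k-1$. We eliminate these by the stress condition, which gives on $\Gamma$
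\begin{equation}\label{trace}
q=\frac{(g_2-(\AAA D\xi)N)\cdot\nu}{|\nu|^2}\ \ \text{(Case L)},\qquad
P(h)=\frac{(\ff_4-\WW_FN)\cdot a^TN}{|a^TN|^2}\ \ \text{(Case N)}.
\end{equation}
Since $P$ is affine when $\iota=0$, the resulting terms are $\RR_{k-1}$.

To the continuity equation we apply the operators $Z_i+\Div Z_i$ and use \eqref{lie}. The term containing $c^{-2}$ contributes $Jc^{-2}\Df Z^\alpha q+\iota\RR_k$. The field $\hat Z^\alpha(aw-g_1)$ is tangent to $\p\OO$. In Case L, $\hat Z^\alpha(aw)=aZ^\alpha w+\RR_{k-1}$, which gives \eqref{L.c} and \eqref{L.f}. In Case N,
\[
\hat Z^\alpha(av)=aZ^\alpha v+a'[DZ^\alpha\xi]\,v+\RR_{k-1}.
\]
By \eqref{swap}, the middle term has the same divergence as $a'[Dv]Z^\alpha\xi$, which is $\RR_{k-1}$. Both vanish near $\p\OO$, because $\xi=\eta-\eta_*$ does. The claim follows.

\subsection*{Step 2: The tangential estimates}
Let $\mathbf u=(\p\xi,w,\iota q)$, where $\p\xi$ is now considered on $\Os$ only. Proposition~\ref{prop:basic}, Step 1 and \eqref{ftc} give
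\begin{equation}\label{tang}
\norm{Z^\alpha\mathbf u(t)}_0\le C\mathcal M(t)\qquad\text{for }|\alpha|=k .
\end{equation}

\subsection*{Step 3: The curl-estimates}
Let $\ZZ=\p^\beta Z^\alpha$ with $|\alpha|+|\beta|=k-1$. The interior equations yield
\begin{subequations}\label{ZZ}
\begin{align}
\Ds^2\ZZ\xi-\Div(\WW_{FF}D\ZZ\xi)&=\ZZ f_1+\RR_{k-1},\label{ZZ.a}\\
\Df\ZZ w+A^TD\ZZ q&=\ZZ f_2+\RR_{k-1},\label{ZZ.b}\\
Jc^{-2}\Df\ZZ q+\tr(aD\ZZ w)&=\ZZ(\iota f_3+\Div g_1)+\RR_{k-1}.\label{ZZ.c}
\end{align}
\end{subequations}
The operator $\curl_\eta$ removes the pressure from \eqref{ZZ.b}, and leaves
\[
\Df\curl_\eta\ZZ w=\curl_\eta\ZZ f_2+\RR_k .
\]
Since $z$ is tangent, this transport equation gives
\begin{equation}\label{curl}
\norm{\curl_\eta\ZZ w(t)}_0\le C\mathcal M(t).
\end{equation}

\subsection*{Step 4: The normal derivatives}
We claim that
\begin{equation}\label{normal}
\norm{\p\ZZ\mathbf u}_0+\norm{D\ZZ q}_0\le C\sum_i\norm{Z_i\ZZ\mathbf u}_0+C\mathcal M .
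\end{equation}
The operators $\Ds$ and $\Df$ are bounded pointwise by the $Z_i$. Hence \eqref{ZZ.b} bounds $D\ZZ q$. Away from $\p\Of$ the $Z_i$ span all directions, so only normal derivatives near $\p\Of$ remain. In the fluid, \eqref{ZZ.c} and \eqref{curl} bound the scalar product and the cross product of $N\cdot D\ZZ w$ with $A^TN$, and so they bound $N\cdot D\ZZ w$. In the solid, the only missing derivative is $N^jN^l\p_j\p_l\ZZ\xi$. It is determined by \eqref{ZZ.a}, since its coefficient matrix $\WW_{FF}[\,\cdot\otimes N,\cdot\otimes N]$ is invertible by \eqref{LH}. This proves \eqref{normal}.

Let $S_j$ be the sum of the norms $\norm{\p^\beta Z^\alpha\mathbf u}_0$ with $|\alpha|=j$ and $|\beta|=k-j$. Commutators of vector fields are of lower order, so \eqref{normal} gives $S_j\le CS_{j+1}+C\mathcal M$ for $j<k$. By \eqref{tang}, $S_0\le C\mathcal M$. Then \eqref{normal} also bounds $\tn{Dq}_{k-1}$.

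If $\iota=0$, it remains to bound $\norm{\p_t^{k-1}q}_0$. By \eqref{trace}, the trace of $\p_t^{k-1}q$ on $\Gamma$ is that of a function whose $H^1$-norm is at most $C(\tn\xi_{k+1}+R_{k-1}+\FF_{k-1})$. Poincar\'e's inequality finishes the proof.
\end{proof}

In Case N we shall use the bound
\begin{equation}\label{Rk}
R_k\le\Pi(E_{k-1}+\FF_{k-1})\,(1+E_k)\qquad(k\ge4).
\end{equation}
It is clear for monomials with at most one factor. Otherwise, let the orders be $n_1\ge n_2\ge\dots\ge1$. If $n_1=1$, all factors are bounded in $L^\infty$. If $n_1\ge2$, apply \eqref{prod} with $s=k-2$, placing the first factor in $H^{k-n_1}$ and the others in $H^{k-1-n_i}$. This is allowed because $(n_1-2)+\sum_{i\ge2}(n_i-1)\le k-2$.

In Case L we need tame estimates for a slightly larger class of systems. A \emph{lower-order perturbation} of \eqref{L} is obtained by adding linear expressions in $(\xi,\p\xi,w,\iota q)$ to the $f_i$, and linear expressions in $\xi$ to $g_1$ and $g_3$. The coefficients are smooth functions of $t$, $x$, $(\cc,\hat p)$ and $\p(\cc,\hat p)$. Put $[U]_j=1+\norm U_{C^{j+3}}$.

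\begin{cor}\label{cor:tame}
Suppose also that $[U]_0\le K$. A smooth flat solution of a lower-order perturbation of \eqref{L}, with smooth flat forcing, satisfies
\[
E_k(t)\le C(k,K,T)\sum_{j=0}^k[U]_{k-j}\int_0^t\FF_j\qquad(k\ge0).
\]
\end{cor}

\begin{proof}
Interpolation of $C^j$-norms gives $[U]_i[U]_j\le C[U]_{i+j}$. It also shows that $R_k$, and the contribution of the perturbation to $\FF_k$, are at most $C\sum_{j\le k}[U]_{k-j}(E_j+\FF_j)$. Now use Propositions~\ref{prop:basic} and~\ref{prop:high}, Gronwall's inequality, and induction on $k$.
\end{proof}

\section{Construction of smooth solutions}\label{sec:smooth}

\subsection{A parabolic \texorpdfstring{$\kappa$}{kappa}-approximation of the linear problem}

Throughout this subsection, $U$ is smooth and $K$-admissible on $[0,T]$.

\begin{lem}\label{lem:M}
For smooth flat $\tilde f_i$, $g_2$ and $\tilde g_3$, system \eqref{M} has a smooth flat solution.
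\end{lem}

\begin{proof}
\emph{Step 1: The variational form.} We may assume that $\tilde g_3=0$. Indeed, solve the transport equation $\psi_t+\Div_\Gamma(\psi z)=-\tilde g_3$ on $\Gamma$ with zero initial value, and subtract from $\xi$ a smooth flat field with this value of $\nu\cdot\xi$. Next solve the transport equation $\Df b+Dz^Tb=\tilde f_2$ with $b(0)=0$, and look for
\[
\mu=b+D\varphi,\qquad q=-\Df\varphi .
\]
Then \eqref{M.b} holds for every $\varphi$, so the vorticity is unaffected by any approximation of $\varphi$. The remaining equations state that, for all $(\xi',\theta)\in H^1(\Os)\times H^1(\Of)$,
\begin{equation}\label{weak}
\begin{aligned}
&\int_\Os\big((\xi_{tt}-2Y\cdot D\xi_t)\cdot\xi'+\AAA D\xi:D\xi'-(Y\cdot D\xi)\cdot(Y\cdot D\xi')\big)-\int_\Gamma\Df\varphi\;\nu\cdot\xi'\\
&\quad+\int_\Of\big((e\Df\varphi)_t\theta+(GD\varphi-e\,z\,\Df\varphi)\cdot D\theta\big)+\int_\Gamma(\psi_t\theta-\psi\,z\cdot D\theta)\\
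&=\int_\Os\tilde f_1\cdot\xi'+\int_\Gamma g_2\cdot\xi'-\int_\Of(Gb\cdot D\theta+\iota\tilde f_3\theta).
\end{aligned}
\end{equation}
Let $\hat\rho$ be a smooth positive extension of $\rho$ to $\Os$. Substitute $\zeta=\hat\rho a\xi$ and $\zeta'=\hat\rho a\xi'$, so that $\psi=\zeta\cdot N$. Write $X=(\zeta,\varphi)$, $X'=(\zeta',\theta)$, and
\[
|X|^2=\norm\zeta_0^2+\iota\norm\varphi_0^2,\qquad\norm X^2=|X|^2+\norm{D\zeta}_0^2+\norm{D\varphi}_0^2 .
\]
Then \eqref{weak} is the case $\kappa=0$ of
\begin{equation}\label{kappa}
\mathfrak m(X_{tt},X')+(\mathfrak b+\mathfrak s)(X_t,X')+(\mathfrak q+\mathfrak l)(X,X')+\kappa(\varphi_t,\theta)_{H^1}=\ell(X').
\end{equation}
The forms have the following properties.
\begin{itemize}
\item $\mathfrak m$ is symmetric, and $\mathfrak m(X,X)$ is comparable to $|X|^2$.
\item $\mathfrak q$ is the symmetric form associated with $Q$. It is bounded by $C\norm X\norm{X'}$, and $\mathfrak q(X,X)\ge\delta\norm X^2-C|X|^2$ by \eqref{garding}.
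\item $\mathfrak s(X,X')=\int_\Gamma(\theta\,\zeta\cdot N-\varphi\,\zeta'\cdot N)$ is antisymmetric and \emph{independent of $t$}.
\item $\mathfrak b$ and $\mathfrak l$ are bounded by $C\norm X\,|X'|$, and $|\mathfrak b(X,X)|\le C|X|^2$. This follows by integration by parts along the tangent fields $Y$ and $z$.
\item $|\ell(X')|\le C\norm{X'}$.
\end{itemize}
The time-derivatives of the forms obey the same upper bounds.

\emph{Step 2: The $\kappa$-independent estimates.} Take increasing finite-dimensional spaces $V_n\times V_n'$ whose union is dense in $H^1(\Os)\times H^1(\Of)$, with $N\in V_1$. Solve \eqref{kappa} in $V_n\times V_n'$ with $\kappa=1/n$ and zero initial values. This is a linear ordinary differential system. When $\iota=0$, the $\kappa$-term allows us to solve for $\varphi_t$, and the system is of first order in $\varphi$. The solution is smooth and flat.

Let $X^j=\p_t^jX$. Differentiate \eqref{kappa} $j$ times and test with $X^{j+1}$. The form $\mathfrak s$ drops out, and the $\kappa$-term is nonnegative. The leading terms of $\mathfrak m$ and $\mathfrak q$ give
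\[
\tfrac12\tfrac d{dt}\big[\mathfrak m(X^{j+1},X^{j+1})+\mathfrak q(X^j,X^j)\big].
\]
In $(\p_t^i\mathfrak q)(X^{j-i},X^{j+1})$ for $i\ge1$, and in $(\p_t^j\ell)(X^{j+1})$, we integrate by parts in time. All other terms are at most $C\sum_{i\le j}(|X^{i+1}|^2+\norm{X^i}^2)$. Gronwall's inequality and induction on $j$ yield
\[
\sup_{[0,T]}\big(|X^{j+1}|+\norm{X^j}\big)\le C_j\qquad\text{independently of }n .
\]
When $\iota=0$ this does not bound the mean of $\varphi$. However, testing with $X'=(N,0)$ bounds $\int_\Gamma\varphi_t$ and all its time-derivatives. Hence a subsequence converges to a flat solution $X\in C^\infty([0,T];H^1\times H^1)$ of \eqref{weak}.

\emph{Step 3: Spatial regularity.} At each time, $\mathfrak q(X,X')$ is the sum of an interior integral of $F\cdot X'$ and a boundary integral of $F'\cdot X'$. Here $F$ is affine in $(X,X_t,X_{tt},DX,DX_t)$ and $F'$ is affine in $X_t$, with smooth coefficients. Thus $X\in C^\infty_tH^r$ implies $F\in C^\infty_tH^{r-1}$ and $F'\in C^\infty_tH^{r-1/2}$.

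The form $\mathfrak q$ is coercive on $H^1\times H^1$ modulo $L^2$. Its commutators with tangential difference quotients, taken on both sides of $\Gamma$ at once, are bounded on $H^1\times H^1$ by Lemma~\ref{lem:pair}. The difference quotient method therefore gives one more tangential derivative, and the interior equations give the normal derivatives. The same argument applies successively to $X^1,X^2,\dots$, so $X\in C^\infty_tH^{r+1}$. By induction $X$ is smooth, and \eqref{M} holds classically.
\end{proof}

\begin{prop}\label{prop:lin}
Every lower-order perturbation of \eqref{L} with smooth flat forcing has a unique smooth flat solution.
\end{prop}

\begin{proof}
Uniqueness follows from Corollary~\ref{cor:tame}. Let $L^\sharp$ be the perturbation which cancels the terms of \eqref{tildes} that contain $(\xi,w,q)$. By Lemma~\ref{lem:M}, $L^\sharp$ is solvable for all smooth flat forcing. We solve any other perturbation by iteration, moving its difference from $L^\sharp$ to the right-hand side. That difference has $\FF_k$-norm at most $C_kE_k$. By Corollary~\ref{cor:tame}, the energies of the successive differences satisfy $E_k^{(n+1)}(t)\le C_k\int_0^tE_k^{(n)}$. The iteration therefore converges in $E_k$ on $[0,T]$ for every $k$.
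\end{proof}

\subsection{Smooth solutions of the nonlinear problem}

\begin{prop}\label{prop:local}
Let $U^0$ be a smooth $K$-admissible state on $[t_0,t_1]$. Let $\ff$ be smooth, and suppose that $\NN(U^0)-\ff$ is flat at $t_0$. Then, on some interval $[t_0,t_0+\tau]$, there is a smooth state $U$ with $\NN(U)=\ff$ and with $U-U^0$ flat at $t_0$.
\end{prop}

\begin{proof}
We may take $t_0=0$. Let $\mathbf X$ be the space of smooth flat triples $(\xi,\dot z,q)$ with $\dot z$ tangent. Let $\mathbf Y$ be the space of smooth flat quadruples $\ff$, with $\ff_4$ defined on $\Gamma$. Both are graded by the $C^k$-norms. Smooth functions on a compact manifold that are flat on its boundary form a tame space \cite[Section~II.1.3]{Ham}. The spaces $\mathbf X$ and $\mathbf Y$ are tame direct summands of products of such spaces, and hence are tame. To see this, use Seeley's extension in $x$ and across $t=t_1$, and the projection which subtracts from $\dot z$ a fixed extension of its normal trace.

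The map $\Phi(V)=\NN(U^0+V)-\NN(U^0)$ is composed of differential operators, traces and $\mathcal E$, so it is smooth and tame. We restrict it to a $C^3$-neighborhood of $0$ on which $U=U^0+V$ is $2K$-admissible. Put $w=\Df\xi+D\eta\,\dot z$. The equation $\NN'(U)(\xi,\dot z,q)=\ff'$, together with the tangency of $\dot z$, is then a lower-order perturbation of \eqref{L} with forcing
\[
(f_1,f_2,f_3)=(\ff_1',\ff_2',0),\qquad(g_1,g_2,g_3)=(\BB\ff_3',\ff_4',0).
\]
Here $\ff_4'$ is extended along the normals and cut off. The variation of $a$ in $\Div(av)$ adds $-a'[Dv]\xi$ to $g_1$, by \eqref{swap}.

By Proposition~\ref{prop:lin}, $\Phi'(V)$ is bijective. Corollary~\ref{cor:tame}, Sobolev embedding and interpolation give, for a fixed $r$ and all $k$,
\[
\norm{\Phi'(V)^{-1}\ff'}_{C^k}\le C_k\big(\norm{\ff'}_{C^{k+r}}+\norm U_{C^{k+r}}\norm{\ff'}_{C^r}\big).
\]
Continuity of the inverse follows from this bound and the identity $L_1^{-1}-L_2^{-1}=L_1^{-1}(L_2-L_1)L_2^{-1}$. Thus Theorem~\ref{thm:NM} applies. By flatness, $\vartheta(t/2\tau)(\ff-\NN(U^0))$ tends to $0$ in $\mathbf Y$ as $\tau\to0$. For small $\tau$ it therefore equals $\Phi(V)$ for some $V$, and $U^0+V$ is the required solution on $[0,\tau]$.
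\end{proof}

\section{Well-posedness of the fluid--solid problem}\label{sec:wp}

We now prove Theorem~\ref{thm:main}, in the frame given by Lemma~\ref{lem:frame}.

\subsection{Existence}

Lemma~\ref{lem:app} provides, for large $\lambda$, smooth states $U^\lambda$ and smooth forcing terms $\ff^\lambda$ supported in $t\le1/\lambda$. The difference $\NN(U^\lambda)-\ff^\lambda$ is flat, the initial values of $U^\lambda$ converge to the given data, and
\begin{equation}\label{unif}
E_m(0)+\sup_t\FF_{m-1}+\int_0^1\FF_m\le C\qquad\text{independently of }\lambda .
\end{equation}
In particular, these states are $K$-admissible at $t=0$ with a common $K$.

By Proposition~\ref{prop:local}, the equation $\NN(U)=\ff^\lambda$ has a smooth solution, for a short time, with the same Taylor series at $t=0$ as $U^\lambda$. As long as it is $3K$-admissible, Proposition~\ref{prop:high}, \eqref{Rk} and \eqref{unif} give
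\[
\sup_{[0,t]}E_m\le M_0+t\,\Pi\Big(\sup_{[0,t]}E_m\Big),
\]
with $M_0$ and $\Pi$ independent of $\lambda$. Moreover, the inequality $\norm f_{L^\infty}^2\le C\norm f_1\norm f_2$ shows that for $|\alpha|\le2$,
\begin{equation}\label{holder}
\norm{\p^\alpha(\p\eta,v,h)(t)-\p^\alpha(\p\eta,v,h)(t')}_{L^\infty}\le C|t-t'|^{1/2}\big(1+\sup E_4\big).
\end{equation}
A continuity argument now gives $T>0$, independent of $\lambda$, with the following property. On any interval $[0,T']\subset[0,T]$ on which the smooth solution exists, $E_m\le2M_0$, the state is $2K$-admissible, and $\eta(t)$ stays in a fixed $C^1$-neighborhood of $\eta(0)$ in which it is a diffeomorphism.

For $k>m$, the bound \eqref{Rk} is linear in $E_k$. Hence Proposition~\ref{prop:high}, Gronwall's inequality and induction on $k$ bound every $E_k$ on such intervals, by constants that depend on $\lambda$ but not on $T'$. A smooth solution on $[0,T')$ with $T'\le T$ therefore extends smoothly to $T'$. Extend it past $T'$ as a smooth state. The residual is flat at $T'$, so Proposition~\ref{prop:local} continues the solution. Thus the smooth solution exists on all of $[0,T]$.

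Finally let $\lambda\to\infty$. By \eqref{holder} and the Arzel\`a--Ascoli theorem, a subsequence of $(\eta,\p\eta,v,h)$ converges in $C^2$. The limit is a $2K$-admissible state which takes the given initial values. It solves \eqref{NL}, because $\ff^\lambda=0$ for $t\ge1/\lambda$. By weak lower semicontinuity, $E_m\le2M_0$ almost everywhere. The constants $T$ and $M_0$ depend only on the frame, on $K$ and on the norms in \eqref{jets}. This gives the uniformity asserted in the theorem.

\subsection{Uniqueness and dependence on the data}

Let $U^1$ and $U^2$ be solutions with $E_4$ bounded, and let $U^1$ be admissible. By \eqref{holder}, $(\p\eta^i,v^i,h^i)\in C^2$. Set
\[
(\xi,w,q)=(\eta^1-\eta^2,v^1-v^2,h^1-h^2),\qquad\mathbf u=(\p\xi,w,\iota q).
\]
Subtracting the two systems, we find that $(\xi,w,q)$ solves \eqref{L} for the state $U^1$, with the following forcing.

First, $|f_i|\le C|\mathbf u|$ pointwise. Second, $a$ is quadratic in $D\eta$, so $a^1-a^2=\bar a'[D\xi]$, where $\bar a'$ is evaluated at $\frac12(\eta^1+\eta^2)$. By \eqref{swap} we may take $g_1=-\bar a'[Dv^2]\xi$. Third, $g_2$ is the Taylor remainder of $\NN_4$, which is quadratic in $(D\xi,q)$. When $\iota=0$, formula \eqref{trace} expresses $q$ on $\Gamma$ as a multiple of $D\xi$. Finally,
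\[
g_3=-N\cdot a^1D\xi\,(z^1-z^2).
\]
Thus $g_2$ and $g_3$ are quadratic in $\mathbf u$, with coefficients of class $C^1$. Since $\mathbf u$ is bounded in $C^1$, they and their first derivatives are bounded pointwise by $C|\mathbf u|$.

It follows that $\FF_{-1}\le\FF_0\le CE_0$. Proposition~\ref{prop:basic} and Gronwall's inequality give \eqref{lip}, and hence uniqueness for \eqref{NL}. Any other solution of \eqref{EE} with this regularity can be written in our frame for a short time beyond any time up to which it agrees with ours. So uniqueness holds for \eqref{EE} as well. \qed

\section{The critical slip speed}\label{sec:crit}

We prove Theorem~\ref{thm:crit}, using coordinates in which $n=e_3$.

\subsection{The impedance of the solid}

For a profile $\xi(y_3)$ with tangential wave vector $e_1$, define the Hermitian form
\[
\mathcal S_\tau(\xi)=\int_{-\infty}^0\big(\mathsf C(i\xi\otimes e_1+\xi'\otimes e_3)-\rho_s\tau^2|\xi|^2\big)\,dy_3 .
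\]
The form $\mathcal S_0$ splits into a plane-strain part and an antiplane part, and is coercive on $H^1$ by Korn's inequality. The associated operator has essential spectrum $[\mu_s,\infty)$. Its eigenfunctions below $\mu_s$ are the traction-free surface waves, so its only eigenvalue there is $\rho_sc_R^2$; see \cite{Ach}. Hence
\begin{equation}\label{Stau}
\mathcal S_\tau\ge(1-\tau^2/c_R^2)\,\mathcal S_0 .
\end{equation}
For $0<\tau<c_R$, let
\[
\xi^\tau=\frac1{\alpha(1-\beta^2)}\Big(i\big(2\alpha\beta e^{\beta y_3}-(1+\beta^2)e^{\alpha y_3}\big),\ 0,\ \alpha\big(2e^{\beta y_3}-(1+\beta^2)e^{\alpha y_3}\big)\Big).
\]
Write $\Sigma(\xi)=\lambda_s(\Div\xi)\mathrm{Id}+2\mu_s\operatorname{sym}D\xi$. A direct computation shows that $\xi=\xi^\tau e^{i(y_1-\tau t)}$ satisfies $\rho_s\xi_{tt}=\Div\Sigma(\xi)$, and that on $y_3=0$
\begin{equation}\label{imp}
\xi\cdot e_3=e^{i(y_1-\tau t)},\qquad\Sigma(\xi)e_3=\II_s(\tau)\,e^{i(y_1-\tau t)}e_3 .
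\end{equation}
Thus $\xi^\tau$ minimizes $\mathcal S_\tau$ under the constraint $\xi_3(0)=1$, and the minimum is $\II_s(\tau)$. Together with \eqref{Stau}, and by continuity at $\tau=0$, this gives
\begin{equation}\label{Smin}
\mathcal S_\tau(\xi)\ge\II_s(\tau)|\xi_3(0)|^2,\qquad\II_s(\tau)\ge\delta\,(c_R-\tau)\qquad(0\le\tau<c_R).
\end{equation}

The function $\II_f$ increases from $0$ to $\infty$ on $[0,c)$. Put
\[
H(\tau)=\tau+\II_f^{-1}(\II_s(\tau)),\qquad\text{so that }s_*=\max_{[0,c_R]}H .
\]
The function $H$ is continuous on $[0,c_R]$ and analytic on $[0,c_R)$. Since $\II_s$ is even, $H'(0)=1$. By \eqref{Smin}, $H(\tau)\ge\tau+\delta'\sqrt{c_R-\tau}>c_R=H(c_R)$ for $\tau$ slightly below $c_R$. Therefore $c_R<s_*<\infty$, and the maximum is attained at some $\tau_*\in(0,c_R)$.

\subsection{Stability below the critical speed}

Let $|\slip|<s_*$. Choose $\tau$ and $\sigma$ as in \eqref{sstar} with $\tau+\sigma>|\slip|$, and set $V=\frac\tau{\tau+\sigma}\slip$. Then $|V|\le\tau$ and $|\slip-V|\le\sigma$. Take the tangential Fourier transform in $\mathcal Q_{x,V}$. By scaling and isotropy, it suffices to bound from below the one-dimensional expression
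\[
\mathcal S_\tau(\xi)+\mathcal T(\varphi)-2\rho\sigma|\xi_3(0)||\varphi(0)|,\qquad
\mathcal T(\varphi)=\rho\int_0^\infty\big(|\varphi'|^2+\gamma^2|\varphi|^2\big)\,dy_3 .
\]
We have $\mathcal T(\varphi)\ge\rho\gamma|\varphi(0)|^2$. By \eqref{Smin}, the expression is therefore at least
\[
\Big(1-\sqrt{\II_f(\sigma)/\II_s(\tau)}\Big)\big(\mathcal S_\tau(\xi)+\mathcal T(\varphi)\big).
\]
This is coercive on $H^1\times H^1$ by \eqref{Stau}, and (S2) follows.

\subsection{Ill-posedness above the critical speed}

Let $\mathscr D=\p_t+\slip\cdot D$. In the rest frame of the solid, the linearized problem is
\begin{alignat*}{2}
\rho_s\xi_{tt}&=\Div\Sigma(\xi)&\quad&\text{in }\mathbb H^-,\\
\mathscr Dw+Dq=0,\qquad c^{-2}\mathscr Dq+\Div w&=0&&\text{in }\mathbb H^+,\\
\Sigma(\xi)e_3+\rho q\,e_3=0,\qquad w_3&=\mathscr D\xi_3&&\text{on }y_3=0 .
\end{alignat*}
Let $|\slip|>s_*$. The function $H$ is holomorphic and nonconstant near $\tau_*$. By the open mapping theorem, every $s\in(s_*,|\slip|)$ close to $s_*$ equals $H(\tau)$ for some complex $\tau$ close to $\tau_*$. This $\tau$ is not real, since $H\le s_*$ at real points. Replacing it by its conjugate if necessary, we have $\operatorname{Im}\tau>0$.

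Rotate the tangential axes so that $\slip\cdot e_1=s$, and put $\sigma=s-\tau$. Then $\II_s(\tau)=\II_f(\sigma)$, and $\alpha,\beta,\gamma$ have positive real parts. Define
\[
\xi=\xi^\tau e^{i(y_1-\tau t)},\qquad\varphi=-\frac{i\sigma}\gamma e^{-\gamma y_3}e^{i(y_1-\tau t)},\qquad w=D\varphi,\qquad q=-\mathscr D\varphi .
\]
The interior equations hold. On $y_3=0$ we have $w_3=i\sigma\xi_3=\mathscr D\xi_3$ and $\rho q=-\II_f(\sigma)\xi_3$, so the stress condition holds by \eqref{imp}. For every $j>0$, the rescaled triple $(j^{-1}\xi,w,q)(jt,jy)$ is again a solution. It decays away from the interface and grows like $e^{jt\operatorname{Im}\tau}$. \qed

\appendix

\section{Constructing \texorpdfstring{$C^\infty$}{smooth}-class data}\label{app}

\begin{lem}\label{lem:app}
Under the hypotheses of Theorem~\ref{thm:main}, for all large $\lambda$ there are a smooth state $U^\lambda$, defined for small $t\ge0$, and a smooth $\ff^\lambda$, vanishing for $t\ge1/\lambda$, such that
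\begin{enumerate}
\item $\NN(U^\lambda)-\ff^\lambda$ is flat;
\item \eqref{unif} holds, with $\FF_k$ defined through \eqref{forcingN};
\item the values of $(\eta,\p\eta,v,h)$ at $t=0$ converge in $C^1$ to those given by the data.
\end{enumerate}
\end{lem}

\begin{proof}
By the chain rule and \eqref{prod}, the functions \eqref{jets} determine formal time-derivatives at $t=0$ in the sliding variables:
\[
\eta_j\in H^{m+1-j}\ \ (j\le m+1),\qquad z_j,h_j\in H^{m-j}\ \ (j\le m).
\]
Compatibility says that, for $j\le m-1$, the field $z_j$ is tangent and the formal derivative $\p_t^j\NN(U)|_{t=0}$ vanishes.

\subsection*{Step 1: Two rules of approximation}
We say that a family of smooth functions $f^\lambda$ \emph{$s$-approximates} $f$ if
\[
\norm{f^\lambda-f}_\sigma\le C\lambda^{\sigma-s}\ \ (0\le\sigma\le s),\qquad\norm{f^\lambda}_\sigma\le C_\sigma\lambda^{\sigma-s}\ \ (\sigma\ge s).
\]
We call the family \emph{$s$-small} if it $s$-approximates $0$. By interpolation, it is enough to check the first bound for $\sigma=0$. Let $S_\lambda$ be extension to $\mathbb R^3$ followed by a smooth Fourier cutoff at frequency $\lambda$. If $f\in H^s$, then $S_\lambda f$ $s$-approximates $f$.

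(a) Let $\cc=(\p\eta,z,h)$, and suppose that for each $j\le m$ its $j$th formal time-derivative is $(m-j)$-approximated. Then any expression $\Psi(x,\cc)\prod_i\p^{\alpha_i}\cc$, with $\Psi$ smooth and of total order at most $n\le m$, is $(m-n)$-approximated. For the $L^2$-bound, place the difference in one factor at a time. Measure that factor in $H^{n-|\alpha_i|}$ and the others in $H^{m-|\alpha_l|}$, and use \eqref{prod} with $s=m$. For the $H^\sigma$-bound with $\sigma\ge m-n$, differentiate. Trade at most $n+\sigma-m$ of the new spatial derivatives for powers of $\lambda$, and use \eqref{prod} again.

(b) Let $\Sigma$ be $\Gamma$ or $\p\Of$, and let $T_\lambda f=\vartheta(\lambda d)\,f\circ\operatorname{pr}$ near $\Sigma$, and $0$ elsewhere, where $\operatorname{pr}$ is the normal projection onto $\Sigma$. Suppose that $f^\lambda$ $s$-approximates $f$, where either $s=0$, or $s\ge1$ and $f=0$ on $\Sigma$. Then $T_\lambda f^\lambda$ is $s$-small. Indeed, the trace inequality $\norm g^2_{H^\sigma(\Sigma)}\le C\norm g_\sigma\norm g_{\sigma+1}$ and interpolation give $\norm{f^\lambda}_{H^\sigma(\Sigma)}\le C\lambda^{\sigma+1/2-s}$ for all $\sigma\ge0$. The collar has width $1/\lambda$, and each normal derivative costs a factor $\lambda$.

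\subsection*{Step 2: The state $U^\lambda$}
Let $U^\lambda$ be the polynomial in $t$ whose time-derivatives at $t=0$ are
\[
S_\lambda\eta_j\ \text{ in }\Os,\qquad S_\lambda z_j-N\,T_\lambda(N\cdot S_\lambda z_j),\qquad S_\lambda h_j ,
\]
with $\eta$ extended to $\OO$ as usual. Its second component is tangent. By (b), the hypothesis of (a) holds. This gives (3) and the bound on $E_m(0)$, and $U^\lambda$ is a state for small $t$.

Let $r_{i,j}=\p_t^j\NN_i(U^\lambda)|_{t=0}$ for all $j\ge0$, where $r_{4,j}$ is extended from $\Gamma$ by $T_\lambda$. By (a), (b) and compatibility:
\begin{itemize}
\item $r_{1,j}$, $r_{2,j}$ and $r_{3,j}$ are $(m-1-j)$-small for $j\le m-1$;
\item $r_{4,j}$ is $(m-j)$-small for $j\le m$.
\end{itemize}
If $\iota=0$, then $\BB r_{3,j}$ is also $(m-j)$-small for $j\le m$. To see this, write $r_{3,j}=\Div X_j^\lambda$, where $X_j^\lambda=\p_t^j(av)|_{t=0}$ is computed from $U^\lambda$. This field is tangent to $\p\OO$, and it $(m-j)$-approximates a field $X_j$. For $j<m$, $X_j$ is divergence-free and tangent to $\p\OO$. Now apply \eqref{B}, using $X_j^\lambda-X_j$ in the $L^2$-bound when $j<m$.

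\subsection*{Step 3: The forcing}
Set
\[
\ff_i^\lambda=\sum_{j\ge0}\vartheta(\lambda_{i,j}t)\,\frac{t^j}{j!}\,r_{i,j},\qquad\lambda_{i,j}\ge\lambda .
\]
Let $k$ be the order of the norm in which this component enters $\FF_m$. Thus $k=m+1$ for $\ff_4$ and, when $\iota=0$, for $\BB\ff_3$; otherwise $k=m$. By Step 2, the $j$th coefficient $r$ is $(k-1-j)$-small for $j\le k-1$. For these $j$ we take $\lambda_{i,j}=\lambda$. Then
\[
\tn{\vartheta(\lambda t)\,t^jr}_l\le C\lambda^{l-k+1}\,\mathbf 1_{\{t\le1/\lambda\}}\qquad(l=k-1,\ k).
\]
So the supremum of the norm of order $k-1$ and the time-integral of the norm of order $k$ are bounded independently of $\lambda$. For $j\ge k$, these two quantities, and the $C^{j-1}$-norm of the $j$th term, tend to zero as $\lambda_{i,j}\to\infty$. We choose $\lambda_{i,j}$ so that all three are at most $2^{-j}$. The series then converges in $C^\infty$, and (1) and (2) follow.
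\end{proof}

\section*{List of Notation}
\begin{center}
\begin{tabular}{ll}
$\iota$ & $1$ for a compressible fluid, $0$ for an incompressible one\\
$\phi,\ u,\ \hh$ & Deformation, Eulerian velocity, Eulerian enthalpy\\
$(Y,\eta_*)$ & The frame\\
$\eta,\ v,\ h,\ z$ & Sliding Lagrangian variables\\
$\Ds,\ \Df$ & Material derivatives of the solid and the fluid\\
$\slip,\ s_*,\ c_R$ & Slip, critical slip speed, Rayleigh speed\\
$G,\ e,\ \nu,\ \AAA,\ Q$ & Coefficients and potential energy (Section~\ref{sec:frame})\\
$E_k,\ \FF_k,\ R_k$ & Norms of the solution, the forcing and the remainders
\end{tabular}
\end{center}

\end{document}
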